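\documentclass[11pt]{amsart}
\usepackage{parskip, geometry, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Int}{\operat{Int}}
\newcommand{\operat}[1]{\operatorname{#1}}

\title[Liouville fillings]{Liouville fillings with prescribed stable diffeomorphism type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact connected almost complex manifold of dimension $2n\geq 6$ with non-empty boundary becomes a Liouville domain after connected sum with enough copies of $S^n\times S^n$.
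There is no condition on the homotopy dimension, the fundamental group or the number of boundary components.
Moreover, finitely many such manifolds with a common boundary are realized, after stabilization, by fillings of a single contact manifold.
In the appendix, we show that no stabilization is needed when there are no handles of index $2n-2$ or $2n-1$.
\end{abstract}

\maketitle

\section{Introduction}

The topology of Stein fillings of dimension $2n\geq 6$ is well understood.
By a theorem of Eliashberg \cite{El90} (see also \cite{CE}), a compact almost complex manifold admits a Stein, or equivalently Weinstein, structure if and only if it is built from handles of index at most $n$.
Giroux and Pardon \cite{GP} showed that all these fillings carry Lefschetz fibrations.
Much less is known about fillings with homology above the middle dimension.
Oba \cite{Oba} described such fillings as total spaces of Lefschetz-Bott fibrations, but they contain closed symplectic submanifolds of positive dimension and are never exact.

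In this article, we ask which manifolds are exact fillings, that is, \textit{Liouville domains}.
A Liouville domain is almost complex and has non-empty boundary, and in dimension at least $6$ no other topological restriction is known.
The classical examples with homology in the highest possible degree $2n-1$, due to McDuff \cite{Mc}, Geiges \cite{Ge}, Mitsumatsu \cite{Mit} and Massot, Niederkr\"uger and Wendl \cite{MNW}, come from homogeneous spaces and hyperbolic dynamics.
The closest general result is the theorem of Eliashberg and Murphy \cite{EM}, which makes any almost complex cobordism into a Liouville cobordism.
It requires an overtwisted concave boundary, and such a boundary can never be filled.

Our main theorem solves the existence problem up to stable diffeomorphism.
For a connected $2n$-manifold $W$, set
$$
W^{(r)}=W\,\#\,r(S^n\times S^n).
$$
An almost complex structure $J$ on $W$ and the standard stable framing of $S^n\times S^n$ determine a stable almost complex structure $J^{(r)}$ on $W^{(r)}$.

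\begin{theorem}\label{thm: main}
Let $(W,J)$ be a compact connected almost complex manifold of dimension $2n\geq 6$ with non-empty boundary.
Then, for every sufficiently large $r$, the manifold $W^{(r)}$ admits the structure of a Liouville domain whose stable almost complex structure is homotopic to $J^{(r)}$.
\end{theorem}

Stabilization does not change the boundary, the homotopy groups below degree $n$, the homology outside degree $n$, or the characteristic classes.
Hence being a Liouville domain imposes no condition on these beyond the existence of an almost complex structure.
For instance, $Y\times[0,1]$ is stably a Liouville domain for every closed connected almost contact manifold $Y$ of dimension at least $5$.
The theorem is false in dimension $4$ (Remark \ref{remark: four}).

The same construction gives contact manifolds with many fillings of prescribed topology.
For Weinstein domains, a result of this type is due to Lazarev \cite{La}.

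\begin{theorem}\label{thm: common}
Let $(W_1,J_1),\ldots,(W_m,J_m)$ be as in Theorem \ref{thm: main}.
Suppose that they have the same boundary $Y$ and that the $J_i$ agree on a collar of $Y$.
Then, there exist a contact structure $\xi$ on $Y$ and integers $r_1,\ldots,r_m\geq 0$ such that each $W_i^{(r_i)}$ is a Liouville filling of $(Y,\xi)$ in the stable class $J_i^{(r_i)}$.
\end{theorem}

The proof goes up four dimensions.
We take a complex surface $F$ with Euler characteristic one, and make a large part of $W\times F$ into a Liouville cobordism $V$ by the theorem of Eliashberg and Murphy.
We then construct a Donaldson submanifold $\Sigma\subset V$, cut out by a section of $TF$, which stays away from the overtwisted end and is therefore a Liouville domain.
Since $V$ is exact, the high power of the prequantum bundle in Donaldson's construction is trivial.
Thus, $\Sigma$ maps to $W$ with degree one, and its stable tangent bundle is pulled back from $W$.
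A relative Lefschetz theorem shows that $\Sigma$ has the topology of $W$ above the middle dimension, and Weinstein handles supply the rest.

Several ingredients have precedents.
Fine and Panov \cite{FP} cut down a larger symplectic manifold by Donaldson's theorem \cite{Do} in order to dominate a given manifold.
Donaldson submanifolds with contact boundary were studied by Presas \cite{Pr}, following \cite{IMP}.
Our treatment of the concave end is modeled on the open books of Giroux and Mohsen \cite{Gi}, and it relies on Mohsen's transversality theorem \cite{Mo}.
The last step follows the surgery-theoretic approach to Stein fillings of Bowden, Crowley and Stipsicz \cite{BCS}.

We show in the appendix that one can take $r=0$ if $W$ is built from handles of index at most $2n-3$.
We do not know whether the stabilization can be removed in the presence of handles of index $2n-2$ or $2n-1$, and our method gives no explicit bound on $r$.

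This article is organized as follows.
In Section \ref{section: prelim}, we state the results that we use.
In Section \ref{section: Donaldson}, we construct Liouville domains inside Liouville cobordisms and prove the Lefschetz theorem for them.
In Section \ref{section: fillings}, we prove Theorems \ref{thm: main} and \ref{thm: common} and examine some examples.
Appendix \ref{section: unstable} contains the unstable result.

\section{Preliminaries}\label{section: prelim}

\subsection{Liouville cobordisms}

A \textit{Liouville cobordism} is a compact manifold $V$ with $\del V=\del_-V\sqcup\del_+V$ and a $1$-form $\lambda$ such that $\omega=d\lambda$ is symplectic and the $\omega$-dual vector field of $\lambda$ points inwards along $\del_-V$ and outwards along $\del_+V$.
It is a \textit{Liouville domain} if $\del_-V=\emptyset$.

An almost complex structure on a cobordism induces almost contact structures on its ends.
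By Borman, Eliashberg and Murphy \cite{BEM}, every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure.
We say that an almost complex structure is \textit{adapted} to a contact structure on an end if it is compatible with the symplectization near that end.

\begin{theorem}[{\cite[Theorem 1.1]{EM}}]\label{thm: EM}
Let $(V,J)$ be a connected almost complex cobordism of dimension at least $6$ with both ends non-empty.
Suppose that $J$ is adapted to contact structures $\xi_\pm$ on $\del_\pm V$ and that $\xi_-$ is overtwisted.
Then, $V$ has a Liouville cobordism structure which induces $\xi_\pm$ and whose almost complex structure is homotopic to $J$ relative to the boundary.
\end{theorem}

\begin{theorem}[{\cite{El90}, \cite[Theorem 13.1]{CE}}]\label{thm: Eliashberg}
Let $(T,J)$ be an almost complex cobordism of dimension $2n\geq 6$ which is built from $\del_-T$ by handles of index at most $n$.
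Suppose that $J$ is adapted to a contact structure $\xi_-$ on $\del_-T$.
Then, $T$ has a Weinstein, and hence Liouville, cobordism structure which induces $\xi_-$ and whose almost complex structure is homotopic to $J$ relative to $\del_-T$.
\end{theorem}

\subsection{Normal maps}\label{section: normal}

A map is \textit{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.
Up to homotopy, such a map is obtained by attaching cells of dimension greater than $k$.
Hence $k$-connectedness is preserved by homotopy pushouts.

Let $B$ be a connected finite complex with a vector bundle $\zeta$.
A \textit{normal map} is a map $f:M\to B$ from a compact manifold together with a stable isomorphism $TM\cong f^*\zeta$.
We use three facts about manifolds of dimension $2n\geq 6$.

\begin{enumerate}
\item[(S1)] A normal map can be made $n$-connected by surgeries in the interior (\cite[Chapter 1]{Wa2}, \cite[Corollary 1]{Kr}).
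\item[(S2)] If $T$ is a connected cobordism and $(T,\del_+T)$ is $(n-1)$-connected, then $T$ is built from $\del_-T$ by handles of index at most $n$ (\cite[Theorem 3]{Wa1}).
\item[(S3)] If two $n$-connected normal maps $M_0\to B$ and $M_1\to B$ with the same boundary are normally bordant relative to the boundary, then $M_0^{(r_0)}$ and $M_1^{(r_1)}$ are diffeomorphic for some $r_0,r_1$. The diffeomorphism is the identity on the boundary and respects the normal maps up to homotopy (\cite[Theorem 2]{Kr}).
\end{enumerate}

\subsection{Quantitative transversality}

Let $(X,\omega,J,g)$ be an almost K\"ahler manifold, $L$ a Hermitian line bundle with a connection of curvature $-2\pi i\omega$, and $\E$ a Hermitian vector bundle with a connection.
Throughout, norms and distances are taken in the metric $kg$, and constants are independent of $k$.
A section $s$ of $\E\otimes L^k$ is called \textit{$K$-bounded} if
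$$
|s|,\ |\nabla s|,\ |\nabla^2s|\leq K,\qquad |\dbar s|,\ |\nabla\dbar s|\leq Kk^{-1/2}.
$$
For a real linear map $u$, let $m(u)$ be the minimum of $|\ell\circ u|$ over the unit covectors $\ell$ of the target.
We say that $s$ is \textit{$\eta$-transverse along} a distribution $\mathcal{D}$ at $x$ if $|s(x)|\geq\eta$ or $m(\nabla s(x)|_{\mathcal{D}})\geq\eta$.

\begin{theorem}[Donaldson \cite{Do}, Auroux \cite{Au}, Mohsen \cite{Mo}]\label{thm: Mohsen}
Let $A\subset X$ be either a compact domain, with $\mathcal{D}=TX$, or a closed real hypersurface, with $\mathcal{D}=TA\cap J(TA)$.
Given $K,\epsilon>0$, there exists $\eta>0$ with the following property.
For all large $k$, every $K$-bounded section of $\E\otimes L^k$ can be made $\eta$-transverse along $\mathcal{D}$ at all points of $A$ by adding an $\epsilon$-bounded section.
\end{theorem}

The hypersurface case is the theorem of \cite[Section 2.2]{Mo}; for the twist by $\E$, see the remark in \cite[Section 2.3]{Mo}.
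The case of a domain is usually stated for $A=X$ closed.
For a general domain, apply the main theorem of \cite{Mo} to the section $e^{-\pi k|w|^2/2}s$ on $X\times\C$ and to a closed submanifold that contains a neighborhood of $A\times\{0\}$ in $X\times\{0\}$ as an open subset.
Then restrict the result to $X\times\{0\}$.

\section{Liouville domains in Liouville cobordisms}\label{section: Donaldson}

This section is devoted to the following proposition.
We allow ourselves to extend a Liouville cobordism by pieces of the symplectizations of its ends.

\begin{proposition}\label{prop: Donaldson}
Let $(V,\lambda)$ be a Liouville cobordism of dimension $2n+4$, $\E\to V$ a complex vector bundle of rank $2$, and $\sigma$ a nowhere vanishing section of $\E$ over $\del_-V$.
Then, $\E$ has a section $s$ whose zero set $\Sigma$ satisfies the following:
\begin{enumerate}
\item[(i)] $s$ is a positive multiple of $\sigma$ on $\del_-V$, and both $s$ and $s|_{\del_+V}$ are transverse to zero;
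\item[(ii)] $(\Sigma,\lambda|_\Sigma)$ is a Liouville domain with $\del\Sigma\subset\del_+V$;
\item[(iii)] the isomorphism $T\Sigma\oplus\E\cong TV|_\Sigma$ defined by the derivative of $s$ is homotopic to a complex linear one, for almost complex structures compatible with $d\lambda$;
\item[(iv)] the inclusion $\Sigma\cup\del_+V\hookrightarrow V$ is $n$-connected.
\end{enumerate}
Moreover, for finitely many such cobordisms whose data $(\lambda,\E)$ agree near a common positive end, the sections can be chosen so that the boundaries $\del\Sigma$ are isotopic, through contact submanifolds cut out transversally by sections of $\E$, to a single one.
\end{proposition}

\subsection{Construction of the section}\label{section: construction}

We may assume that $\del_-V=\{\rho=1\}$ has a collar $[1,5]\times\del_-V$, with first coordinate $\rho$, on which $\lambda=\rho\alpha_-$ for a contact form $\alpha_-$.
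Similarly, write $\lambda=\rho_+\alpha_+$ near $\del_+V=\{\rho_+=1\}$.
We regard $V$ as a compact domain in a slightly larger open manifold.
Choose a compatible almost complex structure $J$ such that
$$
d\rho\circ J=-\lambda \ \text{ on the collar},\qquad d\rho_+\circ J=-\lambda\ \text{ near }\del_+V.
$$
Let $\xi$ denote the contact distribution on the levels of $\rho$ and $\rho_+$.
It is also their distribution of complex tangencies.

Let $L$ be the trivial line bundle with the connection $d-2\pi i\lambda$.
A section of $\E\otimes L^k$ is then just a section of $\E$.
Choose a metric and a connection on $\E$ so that, over the collar, $\E=\C\sigma\oplus\E'$ orthogonally and $\sigma$ is a parallel unit section.

Set
$$
s_0=e^{2\pi k(3-\rho)}\sigma \quad\text{for } \rho\leq 4,
$$
and cut it off to zero on $4\leq\rho\leq 5$ by a fixed function.
Outside $\{\rho\leq 4\}$, the section $s_0$ and its derivatives are exponentially small in $k$.
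On $\{\rho\leq 4\}$, we have
\begin{equation}\label{eqn: s0}
\nabla s_0=-2\pi k\,(d\rho+i\lambda)\,s_0 .
\end{equation}
Hence $\dbar s_0=0$ and $\nabla s_0|_\xi=0$ there.
On the complex line $\xi^\perp$, the map $\nabla s_0$ is a complex linear isomorphism onto $\C\sigma$ whose norm is comparable to $\sqrt{k}\,|s_0|$.

Let $H=\{\rho=3\}$, which is the hypersurface where $|s_0|=1$.
Starting from the zero section and applying Theorem \ref{thm: Mohsen} four times, we obtain $0<\eta\leq 1$ and, for all large $k$, a $1$-bounded section $s_1$ such that:
\begin{enumerate}
\item[(a)] $s_1$ is $\eta$-transverse along $\xi$ on $\del_+V$;
\item[(b)] $s_1$ is $\eta$-transverse along $\xi$ on $H$;
\item[(c)] the $\E'$-component $v$ of $s_1$ is $\eta$-transverse along $\xi$ on $H$;
\item[(d)] $s_1$ is $\eta$-transverse along $TV$ on $V$.
\end{enumerate}
Here each perturbation is taken small compared with the transversality already achieved.
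The perturbations for (a) and (c) are made near the hypersurface in question and cut off by a fixed function, which changes their bounds only by a constant factor.

Choose a function $\chi:V\to[0,1]$ which vanishes on $\{\rho\leq 3/2\}$ and equals $1$ outside $\{\rho\leq 2\}$.
Our desired section is
$$
s=s_0+\chi s_1 .
$$
From now on, $k$ is sufficiently large.
By (\ref{eqn: s0}) and the bounds on $s_1$,
\begin{equation}\label{eqn: dominant}
|s|\geq 1\ \text{ and }\ \frac{\del|s|}{\del\rho}<0\quad\text{wherever } |s_0|\geq 2 .
\end{equation}
This region contains $\{\rho\leq 2\}$.
On its complement, we have
\begin{equation}\label{eqn: dbar}
s=s_0+s_1,\qquad |s|\leq 3,\qquad |\dbar s|+|\nabla\dbar s|=O(k^{-1/2}).
\end{equation}
Note that $\nabla s$ is not bounded uniformly in $k$ near $H$.

\begin{lemma}\label{lemma: transverse}
The section $s$ is $\eta/4$-transverse along $TV$ at every point of $V$.
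\end{lemma}

\begin{proof}
Let $x$ be a point with $|s(x)|<\eta/4$.
By (\ref{eqn: dominant}), we have $|s_0(x)|<2$.
If $|s_0(x)|\leq k^{-1}$, then $s_0$ and $\nabla s_0$ are $O(k^{-1/2})$ at $x$, and the claim follows from (d).

Suppose that $k^{-1}<|s_0(x)|<2$.
Then, $|\rho(x)-3|=O(k^{-1}\log k)$, so $x$ lies at distance $O(k^{-1/2}\log k)$ from $H$.
Since $\nabla s_1$ and $\nabla^2s_1$ are bounded, (b) and (c) hold at $x$ with $\eta/2$ in place of $\eta$.
We distinguish two cases.

If $|s_0(x)|\leq k^{-1/4}$, then $|s_1(x)|<\eta/2$.
As $\nabla s_0|_\xi=0$, condition (b) gives
$$
m(\nabla s)\geq m(\nabla s_1|_\xi)\geq\eta/2 .
$$

If $|s_0(x)|>k^{-1/4}$, we use (c).
The section $v$ is also the $\E'$-component of $s$, so $|v(x)|<\eta/2$ and $m(\nabla v|_\xi)\geq\eta/2$.
Let $\ell=(\ell_1,\ell_2)$ be a unit covector on $\C\sigma\oplus\E'$.
If $|\ell_1|\geq k^{-1/8}$, then restricting to $\xi^\perp$ gives $|\ell\circ\nabla s|\geq ck^{1/8}-1$ for a constant $c>0$.
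Otherwise, restricting to $\xi$ gives
$$
|\ell\circ\nabla s|\geq\frac{\eta}{2}|\ell_2|-k^{-1/8}.
$$
Both bounds exceed $\eta/4$ for large $k$.
\end{proof}

\subsection{The zero set}

\begin{lemma}\label{lemma: zero set}
The section $s$ satisfies {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Proposition \ref{prop: Donaldson}.
\end{lemma}

\begin{proof}
We have $s=s_0$ near $\del_-V$ and $s=s_1$ near $\del_+V$.
Thus, (i) follows from Lemma \ref{lemma: transverse} and (a).

At a point of $\Sigma$, set $u_t=\del s+t\dbar s$ for $t\in[0,1]$.
By Lemma \ref{lemma: transverse} and (\ref{eqn: dbar}), we have $m(u_t)\geq\eta/8$.
A unit vector $w\in\ker u_t$ satisfies $|\del s(w)|=O(k^{-1/2})$, so it lies within $O(k^{-1/2})$ of the complex subspace $\ker\del s$.
Hence each $\ker u_t$ is symplectic.
In particular, $\Sigma$ is symplectic, and the family $u_t$ provides the homotopy in (iii).

At a point of $\del\Sigma$, the same argument with (a) shows that $u_t|_\xi$ is surjective with symplectic kernel.
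It follows that $\ker u_t\cap\xi$ is a symplectic subspace of codimension $2$ in $\ker u_t$.
Equivalently, the $\omega$-duals of $d\rho_+$ and $\lambda$ in $\ker u_t$ have non-zero pairing.
If $Z_t\in\ker u_t$ denotes the dual of $\lambda$, this says that $d\rho_+(Z_t)\neq 0$.
For $t=0$, the subspace is complex and $Z_0$ is the orthogonal projection of the $g$-gradient of $\rho_+$, so $d\rho_+(Z_0)>0$.
By continuity, $d\rho_+(Z_1)>0$.
Since $Z_1$ is the Liouville vector field of $\lambda|_\Sigma$, this proves (ii).
\end{proof}

\subsection{A relative Lefschetz theorem}

Consider the function $f=\log|s|$ on $V\setminus\Sigma$.

\begin{lemma}\label{lemma: index}
At a critical point of $f$, the Hessian of $f$ is negative definite on a subspace of dimension $n+1$.
At a critical point of $f|_{\del_+V}$, the Hessian of $f|_{\del_+V}$ is negative definite on a subspace of dimension $n$.
\end{lemma}

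\begin{proof}
Let $x$ be a critical point of either kind.
By (\ref{eqn: dominant}), the estimates (\ref{eqn: dbar}) hold near $x$.
We also have $|s(x)|\geq\eta/4$.
Otherwise, by Lemma \ref{lemma: transverse} or (a), there would be a vector $w$, tangent to $\xi$ in the boundary case, with $\nabla_ws=s(x)$, and hence $df(w)=1$.

Choose a unit vector $e(x)\in\E_x$ with $s(x)\in e(x)\otimes L^k$, and extend it by radial parallel transport.
Then, $\nabla e(x)=0$ and $|\nabla^2e(x)|=O(k^{-1})$.
Write $s=e\otimes s'+s''$, where $s'$ is a section of $L^k$ and $s''$ is orthogonal to $e$.
We have $s''(x)=0$, and $\dbar s'$, $\nabla\dbar s'$ and $\dbar s''$ are $O(k^{-1/2})$ at $x$.
Moreover,
$$
f=\log|s'|+\frac12\log\left(1+\frac{|s''|^2}{|s'|^2}\right).
$$
The second term has a critical point at $x$, with Hessian $w\mapsto|\nabla_ws''|^2/|s(x)|^2$.
On the complex subspace $\Pi=\ker\del s''(x)$, which has complex codimension at most $1$, this Hessian is $O(k^{-1})$.

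Next, we examine the first term.
Write $\nabla s'=\beta s'$, so that $\operatorname{Re}\beta=d\log|s'|$ and $d\beta=-2\pi ik\omega$.
The form $\beta$ is bounded at $x$.
In the boundary case, this holds because $s=s_1$ near $x$.
At a critical point of $f$, it holds because $\beta$ is purely imaginary, so that $|\beta^{1,0}|=|\beta^{0,1}|$.
Therefore,
$$
\nabla\beta^{0,1}=\frac{\nabla\dbar s'}{s'}-\beta\otimes\beta^{0,1}=O(k^{-1/2})\quad\text{at } x .
$$
Differentiating the identity $2\operatorname{Im}\beta^{0,1}=\operatorname{Im}\beta+d\log|s'|\circ J$, we obtain
\begin{equation}\label{eqn: Levi}
d(d\log|s'|\circ J)=2\pi k\omega+O(k^{-1/2})\quad\text{at } x .
\end{equation}

At a critical point of $f$, set $\phi=\log|s'|$.
In the boundary case, set $\phi=\log|s'|-c\rho_+$, where the constant $c$ is chosen so that $d\phi(x)=0$.
Then, $c=O(\sqrt{k})$, because $\beta$ is bounded and $|d\rho_+|$ is comparable to $k^{-1/2}$.
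Since $d(d\rho_+\circ J)=-\omega$ has norm $O(k^{-1})$, the estimate (\ref{eqn: Levi}) holds for $\phi$ in both cases.
As $x$ is a critical point of $\phi$, it follows that
$$
\Hess\phi(w,w)+\Hess\phi(Jw,Jw)=-d(d\phi\circ J)(w,Jw)=\bigl(-2\pi+O(k^{-1/2})\bigr)|w|^2 .
$$

Thus, the Hessian $Q$ of $f$, respectively of $f|_{\del_+V}$, satisfies $Q(w)+Q(Jw)<0$ for all non-zero $w$ in $\Pi$, respectively in $\Pi\cap\xi$.
These spaces have complex dimension at least $n+1$ and $n$.
A subspace of either of them on which $Q\geq 0$ contains no complex line, so it has at most half the real dimension.
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Donaldson}]
We prove (iv).
For small $\epsilon>0$, the set $\{|s|\leq\epsilon\}$ is a tubular neighborhood of $\Sigma$ that meets $\del_+V$ in a tubular neighborhood of $\del\Sigma$.
The function $f$ attains its maximum along $\del_-V$, which is a regular level.
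After a $C^2$-small perturbation near the critical points, $f$ has no critical point on $\del_+V$, and both $f$ and $f|_{\del_+V}$ are Morse.
By Lemma \ref{lemma: index} and compactness, their indices are at least $n+1$ and $n$, respectively.

We follow the sets $\{f\leq t\}\cup\del_+V$ as $t$ increases from $\log\epsilon$ (see \cite{Lau} for Morse theory on manifolds with boundary).
An interior critical point of index $j$ attaches a $j$-cell.
Near a critical point of $f|_{\del_+V}$ of index $j$, we can write $f=q(y)\pm h+\text{const}$, where $h\geq 0$ is an inward coordinate and $q$ is a quadratic form of index $j$.
For the plus sign, the sublevel set retracts locally to the boundary, and the homotopy type does not change.
For the minus sign, a $(j+1)$-cell is attached.
Hence, up to homotopy, $V$ is obtained from $\Sigma\cup\del_+V$ by attaching cells of dimension at least $n+1$.
This gives (iv).

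For the last statement, choose the same $J$, metric and connection near the common positive end, the same large $k$, and the same first perturbation $s_+$ in Section \ref{section: construction}.
The later perturbations are small compared with the transversality of $s_+$.
Therefore, all sections on the segment from $s$ to $s_+$ are uniformly transverse along $\xi$ on $\del_+V$.
By the proof of Lemma \ref{lemma: zero set}, their zero sets in $\del_+V$ are contact submanifolds.
\end{proof}

\section{Liouville fillings}\label{section: fillings}

\subsection{The ambient cobordism}\label{section: ambient}

Let $(W,J)$ be as in Theorem \ref{thm: main}, and set $Y=\del W$.
Let $F$ be the blow-up of $T^2\times\CP^1$ at a point.
It is a closed connected complex surface with $\chi(F)=1$.
By the Poincar\'e--Hopf theorem, it has a vector field $\sigma$ with a single zero $p$, which is radial in a coordinate ball $B$ centered at $p$.
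No closed Riemann surface has this property, and this is why we work in codimension $4$.

Let $W_0$ be the complement of an open collar of $Y$ in $W$, and let $F_0=F\setminus\Int B$.
After rounding corners, the manifold
$$
V=(W\times F)\setminus\Int(W_0\times F_0)
$$
is a connected almost complex cobordism of dimension $2n+4$ with
$$
\del_-V=\del(W_0\times F_0),\qquad \del_+V=Y\times F .
$$
Let $\pi:V\to W$ be the projection and $\E$ the pull-back of $TF$, so that
\begin{equation}\label{eqn: splitting}
TV=\pi^*TW\oplus\E .
\end{equation}
We regard $\sigma$ as a section of $\E$.
Its zero set is $W\times\{p\}$, which is disjoint from $\del_-V$.

The manifold $V$ is the union of $W_0\times B$ and a collar of $Y\times F$, so it deformation retracts to $(W\times\{p\})\cup(Y\times F)$.
Consequently, $\pi$ induces a homotopy equivalence
\begin{equation}\label{eqn: pushout}
V\cup_{\del_+V}Y\simeq W .
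\end{equation}
Here and below, such unions denote homotopy pushouts.

Homotope the almost contact structures on $\del_\pm V$ to overtwisted contact structures, and extend the homotopy to the almost complex structure of $V$.
By Theorem \ref{thm: EM}, $V$ has a Liouville form $\lambda$ in the homotopy class of the product almost complex structure.
Let $s$ and $\Sigma$ be given by Proposition \ref{prop: Donaldson}, and set $Y'=\del\Sigma$.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By (\ref{eqn: splitting}), the zero set of any transverse section of $\E$ has a normal map to $(W,TW)$.
For $\sigma$, this is the identity of $W$.
For $s$, Proposition \ref{prop: Donaldson} (iii) shows that the stable almost complex structure pulled back from $J$ is homotopic to that of the Liouville domain $\Sigma$.

The linear homotopy from $s$ to $\sigma$ has no zeros on $\del_-V$.
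After a generic perturbation, its zero set in $V\times[0,1]$ is a normal bordism with corners from $\Sigma$ to $W$.
The part $T$ of its boundary that lies in $\del_+V\times[0,1]$ is a normal bordism over $Y$ from $Y'$ to $Y$.
Thus, the normal map
$$
W':=\Sigma\cup_{Y'}T\longrightarrow W
$$
is the identity on the boundary and is normally bordant to the identity of $W$ relative to the boundary.

Applying (S1) over each component of $Y$, we make $T\to Y$ an $n$-connected map by surgeries in the interior of $T$.
This does not change the normal bordism class of $W'$.
Since the composition $Y\to T\to Y$ is the identity, the pair $(T,Y)$ is now $(n-1)$-connected.
By (S2), $T$ is built from $Y'$ by handles of index at most $n$.

We claim that $W'\to W$ is $n$-connected.
By (\ref{eqn: pushout}), it factors up to homotopy as
$$
\Sigma\cup_{Y'}T\longrightarrow\Sigma\cup_{Y'}Y\longrightarrow V\cup_{\del_+V}Y\simeq W .
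$$
The first map is a pushout of $T\to Y$.
We have $\Sigma\cup_{Y'}Y\simeq(\Sigma\cup\del_+V)\cup_{\del_+V}Y$, so the second map is a pushout of the inclusion in Proposition \ref{prop: Donaldson} (iv).
Both are therefore $n$-connected, and the claim follows.

By (S3), there are integers $r_0$ and $r'$ such that, for every $j\geq 0$, we have a diffeomorphism
$$
(W')^{(r'+j)}\cong W^{(r_0+j)}
$$
which is the identity on $Y$ and respects the stable almost complex structures.
We form the $r'+j$ connected sums inside $T$ and denote the resulting cobordism by $T_j$.
It is still built from $Y'$ by handles of index at most $n$.

The normal map gives $T_j$ a stable almost complex structure which, after a homotopy, agrees near $Y'$ with that of $\Sigma$.
The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected, so this structure comes from an almost complex structure on $T_j$ adapted to the contact structure of $Y'$.
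By Theorem \ref{thm: Eliashberg}, $T_j$ is a Weinstein cobordism with negative end $Y'$ in this homotopy class.
Gluing it to $\Sigma$ makes $W^{(r_0+j)}\cong\Sigma\cup T_j$ a Liouville domain in the class $J^{(r_0+j)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: common}]
Form the cobordisms $V_1,\ldots,V_m$ as in Section \ref{section: ambient}.
They agree near $Y\times F$, and we make the same choices there for all of them.
After attaching collars and rescaling, their Liouville forms agree near $Y\times F$.

By the last statement of Proposition \ref{prop: Donaldson}, each $\del\Sigma_i$ is isotopic through contact zero sets to a single $Y'$.
By Gray's theorem, we may add the trace of this isotopy to $\Sigma_i$ as a collar.
Then, the $\Sigma_i$ have the same contact boundary $Y'$, with the same normal map to $Y$.

We can now use the same homotopy of sections over $Y\times F$ and the same surgeries for all $i$, and hence the same cobordism $T$.
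Form enough connected sums inside $T$ for (S3) to apply to every $\Sigma_i\cup T$, and choose one Weinstein structure on the result.
Its positive end is the desired contact structure $\xi$.
\end{proof}

\subsection{Examples}

\begin{example}[Disconnected boundaries]
Let $Y$ be a closed stably almost complex manifold of dimension $2n-1\geq 5$ with any number of components.
The complex bordism groups vanish in odd degrees \cite{Mil}, so $Y$ bounds a connected stably almost complex manifold.
This manifold is almost complex because its boundary is non-empty.
By Theorem \ref{thm: main}, $Y$ has a contact structure with a \textit{connected} Liouville filling.

Taking for $W$ a ball with $m-1$ smaller balls removed, we obtain an $(n-1)$-connected Liouville domain whose boundary consists of $m$ copies of $S^{2n-1}$.
\end{example}

\begin{example}[Fillings of spheres]
Let $M_1,\ldots,M_m$ be closed connected almost complex manifolds of dimension $2n\geq 6$.
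Homotope their almost complex structures to be standard on a ball, and remove this ball.
By Theorem \ref{thm: common}, a single contact structure on $S^{2n-1}$ has Liouville fillings stably diffeomorphic to all the punctured $M_i$.
One may take, for example, $T^{2n}$, $\CP^n$ and a product of surfaces of higher genus.
In contrast, every Liouville filling of the standard contact sphere is diffeomorphic to a ball, by the theorem of Eliashberg, Floer and McDuff \cite{Mc}.
In particular, the contact structure in Theorem \ref{thm: main} cannot be prescribed.
\end{example}

\begin{remark}
The critical set of a symplectic Lefschetz-Bott fibration over a disk is a closed symplectic submanifold (see \cite{Oba}), so it is finite if the total space is exact.
The total space is then obtained from the product of a fiber and a disk by attaching $n$-handles, and it has no homology in degrees $2n-2$ and $2n-1$.
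Thus, many of the fillings given by Theorem \ref{thm: main} carry no such fibration.
This applies to the stabilization of any disk bundle of a complex line bundle over a closed almost complex manifold.
\end{remark}

\begin{remark}\label{remark: four}
Theorem \ref{thm: main} fails for $W=S^3\times[0,1]$.
A Liouville structure on $W^{(r)}$ would induce a tight, and hence standard \cite{El92}, contact structure on a boundary component.
By McDuff \cite{Mc}, the standard $S^3$ is not a component of a disconnected convex boundary of a connected symplectic manifold.
\end{remark}

\appendix
\section{Handles of index at most $2n-3$}\label{section: unstable}

In this appendix, we remove the stabilization when the two highest indices do not occur.
We use the $h$-principle of Casals, Pancholi and Presas \cite{CPP}: a formal isocontact embedding of a closed contact manifold $N$ into a contact manifold of dimension $\dim N+2\geq 5$ is formally isotopic to an isocontact embedding.

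\begin{theorem}
Let $(W,J)$ be a compact almost complex manifold of dimension $2n\geq 6$ which is built from handles of index at most $2n-3$.
Then, $W$ is a Liouville domain whose almost complex structure is homotopic to $J$.
\end{theorem}

\begin{proof}
We argue by induction on the handles.
Let $W_0$ be a union of handles that already has a Liouville form compatible with $J$, and let $h=D^j\times D^{2n-j}$ be the next handle.
If $j\leq n$, we apply Theorem \ref{thm: Eliashberg}.
Suppose that $n<j\leq 2n-3$, so that $n\geq 4$.

Take a small round sphere $S^{2n-j-2}\subset D^{2n-j-1}\subset D^{2n-j}$, and let $Z\subset h$ be $D^j\times S^{2n-j-2}$ with an open ball removed.
It is a connected cobordism of dimension $2n-2$ from
$$
N=S^{j-1}\times S^{2n-j-2}\subset\del W_0
$$
to a sphere, and it is built from $N$ by a single $j$-handle.
Its normal bundle is trivial, and the union of $W_0$ with a tubular neighborhood of $Z$ is isotopic to $W_0\cup h$.

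The normal framing of $Z$ in the ball $h$ is a map from $Z$ to the Stiefel manifold of $2$-frames in $\R^{2n}$.
This map is null-homotopic, because the Stiefel manifold is $(2n-3)$-connected and $Z$ has homotopy dimension at most $2n-3$.
Since $J|_h$ is homotopic to a constant structure, we can homotope $J$ so that $Z$ is an almost complex submanifold with trivial complex normal bundle.
Give $N$ an overtwisted contact structure in the induced almost contact class.
The inclusion of $N$ into the contact manifold $\del W_0$ is then a formal isocontact embedding.
By \cite{CPP}, after an isotopy of the attaching map and a further homotopy of $J$, it is an isocontact embedding, $J$ is again compatible with the Liouville form of $W_0$, and $Z$ is still almost complex.

By \cite{BEM} and Theorem \ref{thm: EM}, $Z$ has a Liouville form $\lambda_Z$ with negative end $N$ in the given homotopy class.
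After attaching a collar to $W_0$ and rescaling, the contact form of $\del W_0$ equals $\lambda_Z|_N+\frac12r^2d\theta$ on a neighborhood $N\times D^2(\epsilon)$ of $N$, for some small $\epsilon>0$.
Glue
$$
\left(Z\times D^2(\epsilon),\ \lambda_Z+\tfrac12r^2d\theta\right)
$$
to $W_0$ along this neighborhood.
The Liouville vector field points outwards along $\del_+Z\times D^2(\epsilon)$, along $Z\times\del D^2(\epsilon)$ and along the rest of $\del W_0$.
Rounding the corners gives a Liouville structure on $W_0\cup h$ in the homotopy class of $J$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} D.~Auroux, \textit{Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. 7 (1997).

\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \textit{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{BCS} J.~Bowden, D.~Crowley and A.~I.~Stipsicz, \textit{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014).

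\bibitem{CPP} R.~Casals, D.~M.~Pancholi and F.~Presas, \textit{The Legendrian Whitney trick}, Geom. Topol. 25 (2021).

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \textit{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{Do} S.~K.~Donaldson, \textit{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem{El90} Y.~Eliashberg, \textit{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990).

\bibitem{El92} Y.~Eliashberg, \textit{Contact $3$-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem{EM} Y.~Eliashberg and E.~Murphy, \textit{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem{FP} J.~Fine and D.~Panov, \textit{Symplectic domination}, Bull. Lond. Math. Soc. 53 (2021); arXiv:1905.05671.

\bibitem{Ge} H.~Geiges, \textit{Symplectic manifolds with disconnected boundary of contact type}, Internat. Math. Res. Notices (1994).

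\bibitem{Gi} E.~Giroux, \textit{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Beijing 2002, Vol.~II.

\bibitem{GP} E.~Giroux and J.~Pardon, \textit{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

\bibitem{IMP} A.~Ibort, D.~Mart\'inez-Torres and F.~Presas, \textit{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. 56 (2000).

\bibitem{Kr} M.~Kreck, \textit{Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem{Lau} F.~Laudenbach, \textit{A Morse complex on manifolds with boundary}, Geom. Dedicata 153 (2011).

\bibitem{La} O.~Lazarev, \textit{Maximal contact and symplectic structures}, J. Topol. 13 (2020); arXiv:1810.11728.

\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \textit{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

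\bibitem{Mc} D.~McDuff, \textit{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{Mil} J.~Milnor, \textit{On the cobordism ring $\Omega^*$ and a complex analogue, I}, Amer. J. Math. 82 (1960).

\bibitem{Mit} Y.~Mitsumatsu, \textit{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).

\bibitem{Mo} J.-P.~Mohsen, \textit{Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. 28 (2019); arXiv:1307.0837, whose numbering we follow.

\bibitem{Oba} T.~Oba, \textit{Lefschetz-Bott fibrations on line bundles over symplectic manifolds}, arXiv:1904.00369.

\bibitem{Pr} F.~Presas, \textit{Submanifolds of symplectic manifolds with contact border}, preprint, 2000.

\bibitem{Wa1} C.~T.~C.~Wall, \textit{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).

\bibitem{Wa2} C.~T.~C.~Wall, \textit{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

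\end{thebibliography}

\end{document}
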